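# LOCAL SPECTRAL STATISTICS OF LARGE RANDOM HERMITIAN TOEPLITZ MATRICES

Claude

*Autonomous unpublished manuscript*

We identify the bulk eigenvalue statistics of large Hermitian Toeplitz matrices with independent Gaussian entries.

Let $F$ and $\rho$ be the distribution function and density of the limiting spectral measure, and put $\kappa(E)=F(E)-E\rho(E)/2$. We prove that the eigenvalues near $E$, scaled by $n\rho(E)$, converge in measure with respect to $E$ to a renewal process. Each gap is the sum of two independent exponential variables with means $\kappa(E)$ and $1-\kappa(E)$. At the center of the spectrum this is the semi-Poisson law observed numerically by Bogomolny.

The same processes are the limits for a family of unitary matrices with random phases, which includes a quantum interval-exchange map.

*Key words and phrases.* Toeplitz matrix, level spacing, semi-Poisson law, displacement rank, universality.

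## 1. Introduction and main results

Let $Z_0$ be a standard normal variable, let $Z_1,Z_2,\dots$ be standard complex normal variables, all independent, and put $Z_{-k}=\overline{Z_k}$. We denote by $\lambda_1\le\dots\le\lambda_n$ the eigenvalues of
$$\mathbf T_n=n^{-1/2}[Z_{i-j}]_{0\le i,j<n}.$$

For real symmetric Toeplitz matrices, Bryc, Dembo and Jiang [8] and Hammond and Miller [13] proved that the spectral measure converges to a symmetric law $\gamma_T$ of unbounded support. The moment computation of [8] gives the same limit for $\mathbf T_n$, since only pairs of opposite slopes contribute. Sen and Virág showed that $\gamma_T$ has a bounded density $\rho$ [17] and found the asymptotics of the top eigenvalue [18].

The local statistics in the bulk are much less understood. Simulations in [13] suggested Poisson spacings in the real symmetric case. For $\mathbf T_n$, Bogomolny [3] found numerically that the spacings are close to the semi-Poisson density $4se^{-2s}$ of [4]; see also [5]. In the Fourier basis the entries of $\mathbf T_n$ decay like the inverse distance from the diagonal. This is the critical decay [14, 15], at which neither Poisson nor Wigner–Dyson statistics are expected; see [10] for recent rigorous work on power-law band matrices.

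Bogomolny, Giraud and Schmit [6] used Ruijsenaars' duality [16] to construct exactly solvable critical ensembles, in which the positions of the sites have a special random law. They note that the insensitivity of the statistics to that law is unproved. We establish such an insensitivity for matrices of displacement rank two, and use it to determine the limit for $\mathbf T_n$.

For $0<\kappa<1$, let $\Xi_\kappa$ be the stationary renewal process with gaps $\kappa e+(1-\kappa)e'$, where $e,e'$ are independent standard exponentials. The gap density is
$$p_\kappa(s)=\frac{e^{-s/\kappa}-e^{-s/(1-\kappa)}}{2\kappa-1},\qquad p_{1/2}(s)=4se^{-2s}.$$
Let $F$ be the distribution function of $\gamma_T$, and define
$$\kappa(E)=F(E)-\tfrac12E\rho(E).\tag{1.1}$$
By Lemma A.1, $0<\kappa(E)<1$ for almost every $E$.

**Theorem 1.1.** *For every continuous $g\ge0$ of compact support,*
$$\lim_{n\to\infty}\int\Big|\mathbb E\,e^{-\sum_i g(n\rho(E)(\lambda_i-E))}-\mathbb E\,e^{-\sum_{t\in\Xi_{\kappa(E)}}g(t)}\Big|\,\gamma_T(dE)=0 .$$

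The limiting level spacing distribution follows.

**Corollary 1.2.** *For every interval $I$, the expectation of $\frac1n\sum_{i<n,\,\lambda_i\in I}\delta_{n(\lambda_{i+1}-\lambda_i)}$ converges weakly to the measure with density $s\mapsto\int_I\rho(E)^2p_{\kappa(E)}(\rho(E)s)\,dE$.*

**Remark 1.1.** Since $\kappa(E)\to1/2$ as $E\to0$, the semi-Poisson law is exact at the center of the spectrum. It is not exact for the whole spectrum, because $\kappa(E)$ is close to $0$ or $1$ for most large $|E|$. The process $\Xi_\kappa$ has linear level repulsion, and its number variance grows with slope $\kappa^2+(1-\kappa)^2$.

We now turn to unitary matrices. Let $P$ be the projection on the first $m$ coordinates of $\mathbb C^N$. Let $\Omega$ be diagonal in the Fourier basis, with independent uniform phases.

**Theorem 1.3.** *Suppose $0<\kappa<1$ and $m/N$ stays in a compact subset of $(0,1)$. Then the eigenphases of $e^{2\pi i\kappa P}\Omega$, multiplied by $N/2\pi$, converge in law to $\Xi_\kappa$.*

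**Remark 1.2.** The interval-exchange map of Bogomolny and Schmit [7] is the product of $\Omega$ and the diagonal matrix with entries $e^{2\pi il\alpha}$, $0\le l<N$. For $\alpha=1/2$ and odd $N$, the relabeling $l\mapsto l/2 \bmod N$ puts it, up to sign, in the form of Theorem 1.3 with $\kappa=1/2$. This proves the semi-Poisson law predicted in [7] for that case.

**Remark 1.3.** We do not treat real symmetric or non-Gaussian Toeplitz matrices, and we do not prove convergence at each individual $E$.

Section 2 attaches $2\times2$ transfer matrices to our models. Section 3 shows that they grow from one scale to the next, which delocalizes the eigenvectors. As a result, a short arc of sites affects the local statistics essentially through one scalar Cauchy variable. Section 4 uses this to exchange arcs between two models. Matching a one-dimensional marginal in a Lindeberg exchange is an idea we take from [9], and for Cauchy laws in spectral problems see [1]. Section 5 compares with a solvable model built on the duality idea of [6, 16], and proves Theorem 1.3. Section 6 proves the local law needed for Gaussian entries, and Theorem 1.1. Counting estimates are postponed to the Appendix.

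## 2. Arrays and transfer matrices

We write $c,C$ for positive constants and $\sigma_1\ge\sigma_2\ge\cdots$ for singular values. Standard facts on Hardy spaces and weights can be found in [12]. Two further facts are used throughout.

First, let $\Psi$ be holomorphic in the unit disc with $\operatorname{Im}\Psi\ge0$, and let $\omega$ be uniform on the circle. Then $\mathbb P(|\Psi(\omega)|>t)\le C|\Psi(0)|/t$. If the boundary values are real, then $\Psi(\omega)$ has the Cauchy law with parameter $\Psi(0)$. For matrix-valued $\Psi$ with Hermitian boundary values, the mean eigenvalue counting measure is the sum of the Cauchy laws whose parameters are the eigenvalues of $\Psi(0)$.

Second (cf. [2]), if $X_1A-AX_2$ has rank $r$ and $\|X_1^{-1}\|\|X_2\|\le\theta<1$, then iteration gives
$$\sigma_{rp+1}(A)\le\theta^p\|A\|.\tag{2.1}$$

### 2.1. Arrays

We regard $\mathbb R\cup\{\infty\}$ as a circle of length one, through $x\mapsto(x-i)/(x+i)$. A point $z$ has *level* $k$ if $|z-i|/|z+i|=1-2^{-k}$. We write $z_k(x)$ for the point of level $k$ on the geodesic from $i$ to $x$, and $d$ for the hyperbolic distance. Everything below is covariant under rotations of the circle. In local estimates we therefore assume $|x|\le2$, so that $z_k(x)$ is within bounded distance of $x+i2^{-k}$.

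An *array* consists of interlacing points $x_j$ (the *sites*) and $y_l$, together with unimodular numbers $\beta_l$. Let $f$ be the rational Herglotz function with poles $x_j$, zeros $y_l$ and $|f(i)|=1$, and let $\chi$ be the indicator of $\{f<0\}$. Write
$$f(z)=\alpha+\sum_j\frac{a_j^2}{x_j-z},\qquad-\frac1{f(z)}=-\frac1\alpha+\sum_l\frac{c_l^2}{y_l-z}.$$
The matrix $O=[a_jc_l/(x_j-y_l)]$ is orthogonal. Define
$$S=O\operatorname{diag}(\beta)O^T,\qquad \tau=\sum_l\frac{\beta_lc_l^2}{1+y_l^2}\,\delta_{y_l},\qquad h(z)=\int\frac{1+yz}{y-z}\,\tau(dy).$$
Put $X=\operatorname{diag}(x_j)$, $b_j=a_jh(x_j)$, $U=(a,b)$ and $J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}$. Then
$$S_{jk}=a_ja_k\frac{h(x_j)-h(x_k)}{x_j-x_k},\qquad[X,S]=UJU^T.\tag{2.2}$$
Let $h^\#(z)=\overline{h(\bar z)}$ and $\Phi_z=(X-z)^{-1}U$. Comparing poles, and using $Sa=\alpha(b-h(\infty)a)$, we get
$$\mathcal M(z):=\begin{pmatrix}f&fh\\fh^\#&fhh^\#-1/f\end{pmatrix}=\mathcal M(\infty)+U^*\Phi_z,\qquad SXS^*=X+U\mathcal M(\infty)^{-1}U^*.\tag{2.3}$$
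In particular, $H(z)=\operatorname{Im}z\,\|\Phi_z\|_{HS}^2$ is positive and harmonic in the upper half-plane.

A sequence of arrays is *admissible*, with parameter $\kappa$ in a compact subset of $(0,1)$, if

- $|\int_I(\chi-\kappa)|+|\tau(I)|\le n^{-c}$ for all arcs $I$;
- every arc of length $\ell\ge n^{-1}\log^8n$ contains at most $Cn\ell$ sites.

Since $\log f$ is the Herglotz integral of $\pi\chi$, at levels up to $c\log n$ we then have
$$\mathcal M(z)=\mathcal M_\infty+O(n^{-c}),\qquad \mathcal M_\infty=\operatorname{diag}(e^{i\pi\kappa},-e^{-i\pi\kappa}).$$
A site $j$ is *regular* if $|S_{jj}|\le1-c/\log n$ and no other site lies within $1/(n\log n)$ of it.

### 2.2. Identities

For a diagonal contraction $\Omega=\operatorname{diag}(\omega_j)$, put
$$R=(1-S\Omega)^{-1},\quad G=\Omega R,\quad W=RS,\quad\mathcal C=i(2R-1),\quad D=(1-\Omega^*\Omega)^{1/2}.$$
The matrices $G$ and $W$ are symmetric, $R=1+SG$, and $\operatorname{Im}\mathcal C=(DR)^*DR$. For nonreal $z,w$ define
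$$\mathcal T(z,w)=I-(z-w)J\Phi_z^TG\Phi_w,\qquad Y^z=(X-z)R\Phi_z,$$
and let $Y_j^z$ be the $j$th row of $Y^z$.

**Lemma 2.1.** (i) *We have $\mathcal T(z,w)\mathcal T(w,y)=\mathcal T(z,y)$, $\det\mathcal T=1$, $Y^w=Y^z\mathcal T(z,w)$, and*
$$(x_j-x_k)W_{jk}=Y_j^zJ(Y_k^z)^T.$$

(ii) *We have*
$$\mathcal P(z,w):=\Phi_z^*\mathcal C\Phi_w+i\,\frac{\mathcal M(z)^*+\mathcal M(w)}{\bar z-w}=\frac{2i\,\mathcal M(z)^*\mathcal T(\bar z,w)}{\bar z-w}.$$
*If $\Omega$ is unitary and $v(z)=\mathcal T(z,i)s$, then $(\bar z-w)v(z)^*\mathcal P(z,w)v(w)$ does not depend on $z,w$.*

(iii) *If $\Omega'=\Omega$ off an arc $B$, then $Q(z)=\mathcal T(i,z)\mathcal T'(z,i)$ is holomorphic off $B$. For $x_j,x_k\notin B$,*
$$W'_{jk}-W_{jk}=Y_j^i\,\frac{Q(x_j)-Q(x_k)}{x_j-x_k}\,J(Y_k'^{\,i})^T.$$
*Any other base point may be used in place of $i$.*

*Proof.* (i) Commuting $X$ through $1-S\Omega$ gives $Y^w=RU\,N(w)$, where $N(w)=I+JU^TG\Phi_w$. Substituting this in $G\Phi_w$ gives $N(w)^{-1}=I-J\Phi_w^TGU$, and then $\mathcal T(z,w)=N(z)^{-1}N(w)$. Since $G$ is symmetric, the adjugate of $\mathcal T(z,w)$ is $\mathcal T(w,z)$, so the determinant is one. Finally, $[X,W]=R[X,S]R^T$.

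(ii) Let $\mathsf y=Y^is$. Then $R\Phi_wv(w)=(X-w)^{-1}\mathsf y$, and (2.3) gives
$$(S\Omega-1)\mathsf y=U\mathcal M(\infty)^{-1}\big[U^*(X-w)^{-1}\mathsf y-\mathcal M(w)v(w)\big].$$
So the bracket does not depend on $w$, and the resolvent identity yields the formula. For unitary $\Omega$ the kernel $\mathcal P$ is Hermitian. The last expression in (ii) is independent of $w$, hence also of $z$.

(iii) With $\Delta=\Omega'-\Omega$ we have $G'-G=R^T\Delta R'$ and $W'-W=W\Delta W'$. By (i), these give both claims, with $Q(z)$ equal to a constant plus $\sum_lJ(Y_l^i)^T\Delta_lY_l'^{\,i}/(z-x_l)$. □

**Lemma 2.2.** *The matrix $\Sigma=DWD-\bar\Omega$ is unitary. Let $A$ be a set of sites with $|\omega_j|<1$. For $j\in A$ replace $\omega_j$ by $\omega_j'=(\omega_j+\tilde\omega_j)/(1+\bar\omega_j\tilde\omega_j)$, and put $\mathsf F=\tilde\Omega(1-\Sigma_{AA}\tilde\Omega)^{-1}$. Then*
$$G'-G=R^TD\mathsf FDR,\qquad W'-W=WD\mathsf FDW,\qquad\frac{\det(1-S\Omega')}{\det(1-S\Omega)}=\frac{\det(1-\Sigma_{AA}\tilde\Omega)}{\prod_A(1+\bar\omega_j\tilde\omega_j)}.$$

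*Proof.* For a vector $u$, let $\psi=R^TDu$. Then $(\psi,\Sigma u)$ is the image of $(S\psi,u)$ under the unitary matrix $\begin{pmatrix}\Omega&D\\D&-\bar\Omega\end{pmatrix}$. Hence $\|\Sigma u\|=\|u\|$. The formulas follow from $(\omega_j'-\omega_j)^{-1}=D_j^{-2}(\tilde\omega_j^{-1}+\bar\omega_j)$. □

When $\tilde\Omega$ is a fixed diagonal unitary times one uniform phase $\omega$, we call this operation *undamping* on $A$. For it,
$$\mathbb P\big(|u^T(G'-G)v|>t\,\|1_ADRu\|\,\|1_ADRv\|\big)\le C/t.\tag{2.4}$$
We also note that, for any matrix $\mathsf Y$ with two columns,
$$\mathsf YJ\mathsf Y^T\ \text{ has the double singular value }\ \sigma_1(\mathsf Y)\sigma_2(\mathsf Y).\tag{2.5}$$

### 2.3. The Toeplitz array

For a unit vector $p$, let $V_p=1+(e^{2\pi i\kappa}-1)pp^*$. Let $\mathcal X$ be a diagonal unitary with distinct entries $x_j$, and suppose that $p$ has no zero coordinate. After a Cayley transform, $V_p\mathcal X$ is a rank-one Hermitian perturbation of $X$. Its eigenvalues $y_l$ therefore interlace the $x_j$, with $\int\chi=\kappa$. Its eigenvectors are the columns of $O$, up to a diagonal unitary factor.

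Now let $\mathcal X$ be the cyclic shift on $\mathbb C^N$ and $S=e^{2\pi i\kappa P}$. Then $V_{e_0}\mathcal X=S(V_{e_m}\mathcal X)S^*$. In the Fourier basis, $S$ is therefore the matrix of an array, up to two diagonal unitary factors. These only change the basis and rotate the phases $\omega_j$, and we suppress them.

Here $\chi$ is periodic. The measure $\tau$ is proportional to the cross spectral measure of $e_0$ and $e_m$ for $V_{e_0}\mathcal X$, so its Fourier coefficients of order below $\min(m,N-m)$ vanish. Thus the array is admissible and all sites are regular. At levels up to $0.9\log_2N$, and up to negligible errors, $\mathcal M=\mathcal M_\infty$ and the columns of $\Phi_z$ are geometric sequences starting at $e_0$ and $e_m$. One of them lies in the range of $P$ and the other in its kernel.

Take $N=4n$ and $m=n$. Embedding $\mathbf T_n$ in a Gaussian circulant gives $\mathbf T_n=P\xi P$, where $\xi$ is diagonal in the Fourier basis with i.i.d. $N(0,4)$ entries. Let $p$ denote their density. For $\operatorname{Im}\zeta>0$ and a diagonal matrix $w$, put
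$$\omega_j=\frac{w_j-\zeta}{w_j-\bar\zeta},\qquad S=e^{-2i(\arg\zeta)P},\qquad\mathsf G=(PwP)^{-1}.$$
Then
$$(1-S\Omega)(w-\bar\zeta)=2i\operatorname{Im}\zeta\,(1-P+\zeta^{-1}Pw).$$
So $1-S\Omega$ is singular exactly when $PwP$ is. Moreover, for $j\ne k$,
$$P\mathcal CP=\frac{\operatorname{Re}\zeta-|\zeta|^2\mathsf G}{\operatorname{Im}\zeta},\qquad|W_{jk}|=\frac{|w_j-\bar\zeta||w_k-\bar\zeta|}{2\operatorname{Im}\zeta}|\mathsf G_{jk}|,\qquad|\Sigma_{jk}|=2\sqrt{\operatorname{Im}w_j\operatorname{Im}w_k}\,|\mathsf G_{jk}|.\tag{2.6}$$
Each of the four $P$-blocks of $\mathcal C$ is an affine function of the same block for $\zeta=i$.

We call a site *Gaussian* if $w_j=\xi_j-E$. We call it *uniform* if $\omega_j$ is uniform, which here means that $w_j$ is Cauchy with parameter $\zeta$.

## 3. Growth and delocalization

A *system* is an admissible array together with independent unimodular $\omega_j$, of densities $p_j\le C$, such that for deterministic vectors $u,v$,
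$$\mathbb P(|u^TGv|>t\|u\|\|v\|)\le C/t.\tag{W}$$
The same bound then holds for $R$, $W$ and $\mathcal C$. A system may depend on a random parameter $E$. In that case independence is conditional on $E$, while $\mathbb P$ includes the average over $E$.

We say that a system satisfies the *local law* (L) if there is a random contraction $\Omega^0$, its *center*, with two properties.

- For any fixed partition of the circle into arcs, undamping $\Omega^0$ independently on these arcs reproduces the law of $\Omega$, up to $o(1)$ in total variation.
- The mean of $\|\mathcal T^0(z,i)-I\|+\|\mathcal T^0(\bar z,i)-I\|$ over the points $z$ of level $c\log n$ tends to zero in probability.

If all phases are uniform, then (W) and (L) hold, with $\Omega^0=0$.

By (W) and Harnack's inequality, for $z,w$ in the upper half-plane,
$$\mathbb P\big(\|\mathcal T(z,w)\|>t\,e^{Cd(z,w)}(1+H(z))\big)\le C/t,\tag{3.1}$$
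and likewise for $\mathcal T(\bar z,w)$. Hence a small power of the function $\|Q\|$ of Lemma 2.1(iii) is locally integrable in expectation across the real axis. By subharmonicity, the supremum of $\|Q\|$ on a compact set off $B$ has a polynomial tail.

For a unit vector $\phi$, the quantity $\Psi=\phi^*\mathcal C\phi$ has derivative $2|(R\phi)_l|^2$ in $\arg\omega_l$. It runs at most once through the real line as $\omega_l$ turns. Therefore
$$\mathbb E\big[|(R\phi)_l|^2/(1+\Psi^2)\big]\le C.\tag{3.2}$$

**Lemma 3.1.** *Let $x$ be uniform, $z_l=z_l(x)$ and $u_l=\log\|\mathcal T(z_l,z_{k_0})\|$. Then $\log\|\mathcal T(z_{l+1},z_l)\|$ has an exponential tail. For $k_0\le k<l$ and every $p$,*
$$\mathbb P(u_l<u_k-t\sqrt{l-k})\le C_pt^{-p}.$$

*Proof.* The mean of $H$ on each level is $H(i)\le C$, so (3.1) gives the first claim. Realize $x$ as the exit point of a Brownian motion started at $i$, and let $\mathsf b_l$ be its first point of level $l$. The distance $d(\mathsf b_l,z_l)$ has an exponential tail, so by (3.1) we may replace $z_l$ by $\mathsf b_l$. Given $\Omega$, the process $\log\|\mathcal T(\mathsf b_l,\mathsf b_{k_0})\|$ is a submartingale. Its increments are bounded in every $L^p(\mathbb P)$. Apply Burkholder's inequality to its martingale part. □

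**Lemma 3.2.** *Assume* (L). *Outside one event of probability $o(1)$, for every $p$ and every $m\le c\log n$,*
$$\mathbb P\big(\log\|\mathcal T(z_m(x),i)\|<m^{0.9}\big)\le C_pm^{-p}.$$

*Proof.* The Hermitian matrix $\mathcal P(i,i)$ has determinant $-1$, so there is a unit vector $s$ with $s^*\mathcal P(i,i)s=0$. We call $v(z)=\mathcal T(z,i)s$ a *null solution*. By Lemma 2.1(ii),
$$v(z)^*\mathcal P(z,w)v(w)=0\quad\text{for all }z,w.\tag{3.3}$$
We show that the direction of $v$ must vary. Subharmonicity then turns this variation into growth.

Let $L$ be a power of two, to be taken polynomially large in $m$. A *row* below a point $z_0$ of level $k$ consists of $L$ equally spaced points $z_a$ of level $k+\log_2L$, over the arc of length $2^{-k}$ under $z_0$. Let
$$\mathbf P=\big[\sqrt{\operatorname{Im}z_a\operatorname{Im}z_b}\,\mathcal P(z_a,z_b)\big].$$
For a unit vector $\mathsf v\in\mathbb C^2$, let $\mathbf P(\mathsf v)$ be its $L\times L$ compression to the direction $\mathsf v$.

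*Means.* Consider the conditional expectation given $E$ of the function in (L), restricted to an event of probability $1-o(1)$. It has a harmonic majorant whose value at $i$ tends to zero in probability. By Doob's inequality, outside an event of probability $o(1)$ this majorant stays small along the Brownian path.

Let $z_0$ be a point where it is small. By Lemma 2.1(ii), after deleting a small fraction of the indices, the value of $\mathbf P$ at the center is close in norm to $-\mathcal M_\infty^*\otimes\mathrm{Sz}$. Here
$$\mathrm{Sz}=\big[2i\sqrt{\operatorname{Im}z_a\operatorname{Im}z_b}/(z_b-\bar z_a)\big]$$
has its spectrum in $[c,C]$. By the Cauchy law and interlacing, there are constants $c_1,K$ with the following two properties. For every $\mathsf v$, the matrix $\mathbf P(\mathsf v)$ has on average at least $2c_1L$ eigenvalues of modulus above $2$. The matrix $\mathbf P$ has on average at most $c_1L/8$ eigenvalues of modulus above $K/2$.

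*Fluctuations.* Partition the circle into $O(L)$ arcs of length $2^{-k}/L$ near the row, and one outer arc. Resample the phases on one arc $B$. By Lemma 2.1, with base point $z_0$, the kernel $\mathcal P(z,w)$ changes by
$$2i\mathcal M(z)^*\mathcal T(\bar z,z_0)\,\frac{Q(\bar z)Q(w)^{-1}-I}{\bar z-w}\,\mathcal T(z_0,w).$$
With probability $1-L^{-3}$, all factors are at most $L^C$ in units of the row. The middle factor is holomorphic off $B$, and its expansion about $B$ converges geometrically on the row. So $\mathbf P$ changes by a matrix of rank $C\log L$ plus a matrix of norm $1/L$.

By the Efron–Stein inequality, Lipschitz versions of the above counts have variance at most $CL\log^2L$. Thus, with probability $1-L^{-1/2}$, the matrix $\mathbf P(\mathsf v)$ has at least $c_1L$ eigenvalues of modulus above $1$ for every $\mathsf v$ in a fixed fine net, and $\mathbf P$ has at most $c_1L/4$ eigenvalues of modulus above $K$.

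*Gain.* On this event, for every $\mathsf v$, a fixed fraction of the vectors $v(z_a)$ make an angle at least $c$ with $\mathsf v$. Otherwise (3.3) would place $\mathbf P(\mathsf v)$ within distance less than $1$ of a matrix of rank less than $c_1L$.

Take $\mathsf v=v(z_0)/|v(z_0)|$. The function $\log|\mathsf v^*v(z)|$ is subharmonic. So the mean increment of $\log|v|$ along the Brownian path, from $z_0$ to the level of the row, is at least $c$ times the fraction of row positions for which the event holds.

Divide the first $m$ levels into steps of $\log_2L$ levels. With probability $1-Cm L^{-1/2}$, the compensator of $\log|v|$ is at least $cm/\log L$. By Burkholder's inequality, its martingale part is at most $m^{0.6}$ with probability $1-C_pm^{-p}$. Take $L\asymp m^{2p+2}$, and pass from $\mathsf b_m$ to $z_m(x)$ by (3.1). □

Let $K$ be the level with $2^{-K}\asymp n^{-1}\log^8n$. Let $j$ be a random regular site, independent of $\Omega$, that takes each value with probability at most $C/n$. Let $x$ be uniform within $2^{-K}$ of $x_j$, so that $x$ has a bounded density. Fix $k_0\le\frac12\log_2n$, and put
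$$\mathsf z_l=z_{k_0+l}(x),\qquad M_l=\mathcal T(\mathsf z_l,\mathsf z_0),\qquad Y_j=Y_j^{\mathsf z_0}.$$
Let $\mathcal E_q$ be the event that $\log\|M_l\|\ge l^{0.9}$ for all $q\le l\le c\log n$.

**Lemma 3.3.** *On $\mathcal E_q$, except with probability $C/q+o(1)$,*
$$\sum_{k:\,|x_k-x_j|\le2^{-k_0-q}}|W_{kj}|^2\le e^{-\sqrt q}\,n|Y_j|^2,\tag{3.4}$$
*and $Y_j$ makes an angle at most $e^{-\sqrt q}$ with the top right singular direction of $M_q$.*

*Proof.* Write $r_l=\|M_l\|$ and $L=K-k_0$. By Lemma 3.1 we may assume that, for $q\le k\le l\le L$,
$$\|\mathcal T(\mathsf z_{l+1},\mathsf z_l)\|\le e^{l^{0.1}},\qquad r_l\ge r_ke^{-l^{0.6}},\qquad r_l\ge e^{l^{0.85}}.$$
Below, $\Lambda$ denotes various powers of $\log n$. A site is *near* if it is within $2^{-K}$ of $x_j$. The assertions of the next three paragraphs hold with probability $1-o(1)$.

Let $u$ be the part of $Se_j$ carried by the sites that are not near. By (2.2), $\|u\|^2\le C|U_j|^22^KH(\mathsf z_L)$. By Markov's inequality this is at most $\log^{-5}n$. Let $s_j$ be the value of $W_{jj}$ at $\omega_j=0$; it is unimodular. Row $j$ of $W=S+S\Omega W$ reads
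$$\sum_{k\ne j}S_{jk}\omega_kW_{kj}=\frac{s_j-S_{jj}}{1-\omega_js_j}.$$
The right side has modulus at least $c/\log n$. The sites that are not near contribute $u^TGSe_j$, which is smaller by (W). Hence some near $k\ne j$ has $|W_{jk}|\ge1/\Lambda$.

By (W), $|Y_l^{\mathsf z_L}|\le\Lambda/\sqrt n$ for all near $l$. The rows $Y_j^{\mathsf z_L}$ and $Y_k^{\mathsf z_L}$ have determinant of modulus $|x_j-x_k||W_{jk}|\ge1/(n\Lambda)$. Multiplying by $M_L$ gives $\max(|Y_j|,|Y_k|)\ge r_L/(\Lambda\sqrt n)$.

For $\psi=R\phi$ we have $\psi_j=\psi_j^\circ+\omega_k(1-\omega_ks_k)^{-1}W^\circ_{jk}\psi^\circ_k$, where $^\circ$ denotes the value at $\omega_k=0$. Since $\omega_k$ has a bounded density, a union bound gives $|\psi_j|\ge|W_{jk}\psi_k|/\Lambda$ for all near $k\ne j$. We conclude that
$$\sqrt n\,|Y_j|\ge r_L/\Lambda.\tag{3.5}$$

Let $\mathsf e_l$ be the top right singular direction of $M_l$. A row vector $y=y_0M_l$ satisfies $\sin\angle(y,\mathsf e_l)\le|y_0|/(r_l|y|)$. Therefore
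$$\sin\angle(Y_j,\mathsf e_k)\le\sum_{l=k}^{L-1}\frac{e^{l^{0.1}}}{r_lr_{l+1}}+\frac\Lambda{r_L^2}\le\frac{Ce^{-k^{0.8}}}{r_k}.$$
This proves the claim about angles. It also gives $|Y_j^{\mathsf z_k}|=|Y_jM_k^{-1}|\le Ce^{-k^{0.8}}|Y_j|$.

Consider the sites $l$ at distance about $\delta=2^{-k_0-k}$ from $x_j$. By (3.2) and (W) we may assume, for all $k\ge q$, that $\sum_l|Y_l^{\mathsf z_k}|^2\le e^{k^{0.1}}n\delta^2$. By Lemma 2.1(i), these sites contribute at most $Ce^{k^{0.1}}n|Y_j^{\mathsf z_k}|^2$ to (3.4). The near sites contribute at most $\Lambda$, which is negligible by (3.5). Summing over $k$ finishes the proof. □

Replacing $\omega_j$ by $\omega_j^*=\bar s_j$ makes $1-S\Omega$ singular, with null vector $We_j$. We call this *tuning* the site $j$. For weights $\mu_l=\mu_l(\omega_l)\ge0$, write $\|\psi\|_\mu^2=\sum\mu_l|\psi_l|^2$.

**Lemma 3.4.** *For a unit vector $\phi$, with the weights evaluated after tuning $j$,*
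$$\sum_j\mathbb E\Big[\mu_j\,p_j(\omega_j^*)\,\frac{|\phi^TWe_j|^2}{\|We_j\|_\mu^2}\Big]\le C.$$

*Proof.* Let $\psi$ be the eigenvector of $S\Omega$ whose eigenvalue is nearest to $1$. Split the event $\{|\phi^T\mathcal C\bar\phi|>t\}$ using the partition of unity $\mu_j|\psi_j|^2/\|\psi\|_\mu^2$. In the variable $\arg\omega_j$, this event is an interval around $\omega_j^*$ of length asymptotic to $4|\phi^T\psi|^2/(t|\psi_j|^2)$. Multiply by $t$, let $t\to\infty$, and use (W) and Fatou's lemma. □

## 4. Comparison of two systems

In this section each site is either uniform, or a Gaussian site of the Toeplitz array. In the second case $\rho(E)\ge c$. Gaussian systems are shown to satisfy (W) and (L) in Section 6.

A *flux* is a vector $\nu$, with $0\le\nu_j\le C/n$, that is constant on each of finitely many arcs. It defines flows
$$\omega_j(t)=\omega_j\frac{1+i\pi t\nu_j}{1-i\pi t\nu_j}\quad\text{(uniform sites)},\qquad w_j(t)=w_j+\frac{4t\nu_j}{\rho(E)}\quad\text{(Gaussian sites)}.$$
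For bounded $t$ these preserve the law of $\Omega$ up to $o(1)$ in total variation. The *roots* are the real zeros of $\det(1-S\Omega(t))$. Their intensity is bounded, because the densities $p_j$ are. With $\vartheta_j(t)=\arg\omega_j(t)$, the roots are counted by the increments of
$$\mathcal N(t)=\frac1{2\pi}\sum_j\vartheta_j(t)-\frac1\pi\operatorname{Im}\operatorname{tr}\log(1-S\Omega(t)).\tag{4.1}$$

Let $\mu_j=\vartheta_j'(0)$ and $\mathcal L=\sqrt\mu\,\mathcal C\sqrt\mu$. The Hilbert–Schmidt norm of $\mathcal L$ is tight. A number $t$ is a root exactly when $\mathcal C-\cot((\vartheta(t)-\vartheta(0))/2)$ is singular on the support of $\nu$. So in bounded windows the roots are, up to $o(1)$, the numbers $2/\lambda$ with $\lambda$ an eigenvalue of $\mathcal L$. Tuning $j$ adds to $\mathcal C$ an infinite multiple of the projection on $We_j$. It thus creates a root at $0$ and replaces $\mathcal L$ by its compression to $(\sqrt\mu\,We_j)^\perp$.

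Fix $g\in C_c^1$ with $g\ge0$, and let $\mathcal F=\exp(-\sum g(t))$, the sum being over the roots.

### 4.1. Moving the flux

**Lemma 4.1.** *Assume* (L), *and divide the circle into arcs $I$ of length $2^{-q}$. Let the fluxes $\nu^0,\nu^1$ give the same total to each $I$, up to $o(1)$, and let all but $o(1)$ of each be carried by regular sites. Then*
$$\limsup_n\mathbb E\big|\mathbb E_{\nu^0}[\mathcal F\mid E]-\mathbb E_{\nu^1}[\mathcal F\mid E]\big|\le\epsilon(q),$$
*where $\epsilon(q)\to0$ depends only on $g$ and on the constants in the hypotheses.*

*Proof.* Interpolate linearly, with $\dot\nu=\nu^1-\nu^0$ and parameter $\theta$. Differentiate each root by the Hellmann–Feynman formula. In the term of site $j$, change variables from $\vartheta_j$ to the root. This gives
$$\frac d{d\theta}\mathbb E[\mathcal F\mid E]=\sum_j\dot\nu_j\int tg'(t)\,\mathbb E[\pi_j\mathcal F_t^j\mid E]\,dt+o(1).\tag{4.2}$$
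Here $\mathcal F_t^j$ is the functional for the system with $j$ tuned and all roots shifted by $t$; it does not depend on $\omega_j$. The factor $\pi_j$ is $1$ for a uniform site. For a Gaussian site it is $4p(\xi_j^*)/\rho(E)$, where $\xi_j^*$ is the tuned value. The right side of (4.2) is bounded, so we may keep $\theta$ away from $0$ and $1$.

Let $x_I$ be the midpoint of $I$ and $\mathsf e_I$ the top right singular direction of $\mathcal T(z_q(x_I),i)$. Define $\psi^I_l=Y_l^iJ\mathsf e_I^T/(x_l-x_I)$ if $|x_l-x_I|>2^{-\sqrt q}$, and $\psi_l^I=0$ otherwise.

Apply Lemmas 3.2 and 3.3 with $k_0=0$, once at level about $\sqrt q$ and once at level $q$. Together with Lemma 2.1(i) and (3.2), they show that for $j\in I$ the vector $We_j$ is within $\epsilon\sqrt n|Y_j^i|$ of a multiple of $\psi^I$. Here $\epsilon$ and the exceptional probability tend to zero with $1/q$, on average over $j$.

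On the other hand, $Y_j^i=(x_j-i)(We_j)^TS^{-1}\Phi_i$. So Lemma 3.4 shows that $|Y_j^i|/\|We_j\|_\mu$ is tight under the weights $\nu_j\pi_j$. The angle between $\sqrt\mu\,We_j$ and $\sqrt\mu\,\psi^I$ is therefore small.

Tuning a Gaussian site also changes the single weight $\mu_j$. This is negligible for most $j$, by (3.4) and the Hilbert–Schmidt bound on $\mathcal L$. Hence we may replace $\mathcal F_t^j$ in (4.2) by a variable $\mathcal F_t^I$ that depends only on $I$.

It remains to replace $\pi_j$ by $1$ on Gaussian sites. Group these in blocks $B$ of a fixed large number $b$ of consecutive sites. The variables $1/\pi_k$ are tight, by Lemma 6.1. So for most $B$, and each $k\in B$, the variable $\mathcal F^I_t$ is close to $\mathcal F_t^k$, which does not depend on $\omega_k$. By the Efron–Stein inequality, for $q$ large in terms of $b$, it is close to a function of the phases outside $B$. Given those phases, the mean of $b^{-1}\sum_{j\in B}\pi_j$ is close to $1$, by Lemma A.1(iii).

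Since $\sum_{j\in I}\dot\nu_j=o(1)$, the proof is complete. □

### 4.2. Exchanging an arc

Let $t_0,\dots,t_k$ be independent standard Cauchy variables. Let $\phi$ be a bounded function of the differences of $\mathbf N=(\mathcal N(t_0),\dots,\mathcal N(t_k))$.

Consider two systems satisfying (L) whose sites and phases agree off an arc $B$ of length $2^{-m}$. Suppose that they have the same flux, carried by sites at distance at least $r$ from $B$. Let $3B$ be the tripled arc, and let the subscript $o$ denote the sites outside it. We assume that the matrices $\Sigma$ of the two centers satisfy
$$\sum_p\sigma_p(\Sigma^0_{oo}-\Sigma'^{\,0}_{oo})^{1/3}\to0\quad\text{in probability.}\tag{M}$$
Let $\epsilon_B$ be the sum, over the two systems, of $\mathbb P(\log\|\mathcal T(z_m(x),i)\|<m^{0.9})$, with $x$ uniform in $B$.

**Lemma 4.2.** *For large fixed $m$,*
$$\mathbb E\big|\mathbb E[\phi(\mathbf N)-\phi(\mathbf N')\mid E,t_0,\dots,t_k]\big|\le C_r\,m2^{-m}\big(\epsilon_B+e^{-c\sqrt m}\big)+o(1).$$

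*Proof.* By (L), we may produce the phases on $3B$ by undamping with one uniform phase $\omega$. Let $\mathbb E_\omega$ denote the average over $\omega$ alone.

*Step 1: the mean nearly determines the law.* For an integer-valued variable $V$, put
$$\operatorname{ex}(V)=\min_{l\in\mathbb Z}\mathbb E_\omega\operatorname{dist}(V,\{l,l+1\}).$$
Normalize $\mathbf N$ to have integer coordinates, and let $\hat\phi(y)=\int_0^1\phi(\lfloor y_0+u\rfloor,\dots,\lfloor y_k+u\rfloor)\,du$. This function is Lipschitz and equals $\phi$ at integer points. It is affine on every polytope $\{l_{ab}\le y_a-y_b\le l_{ab}+1\ \text{for all }a<b\}$ with integer $l_{ab}$. Taking for $l_{ab}$ the minimizers in the definition of ex, we get
$$|\mathbb E_\omega\phi(\mathbf N)-\hat\phi(\mathbb E_\omega\mathbf N)|\le C\sum_{a<b}\operatorname{ex}(\mathcal N(t_a)-\mathcal N(t_b)).\tag{4.3}$$

*Step 2: the means agree.* The mean $\mathbb E_\omega$ of (4.1) is obtained, up to a constant, by putting the phases on $3B$ at their centers. By (L), the phases outside $3B$ are also undamped centers, at each fixed time $t$ and up to $o(1)$ in total variation. Apply Lemma 2.2 to these outer phases. The increments of $\mathbb E_\omega\mathcal N$ in the two systems then differ only through the terms $\operatorname{tr}\log(1-\Sigma^0_{oo}\tilde\Omega)$.

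Interpolate linearly between $\Sigma^0_{oo}$ and $\Sigma'^{\,0}_{oo}$. The ratio of determinants is $\det(1-\theta\mathsf K)$, where $|\mathsf K_{pq}|$ is $\sqrt{\sigma_p\sigma_q}$ times a variable with tail $C/t$. By (M), the trace norm of $\mathsf K$ tends to zero in probability. So the two values of $\hat\phi(\mathbb E_\omega\mathbf N)$ agree up to $o(1)$.

*Step 3: only the second channel matters.* Let $S_t$ be the $3B\times3B$ block of $\Sigma$, computed with the phases on $3B$ at their centers and the others at time $t$. It is unitary for real $t$, and a holomorphic contraction for $\operatorname{Im}t>0$.

By Lemma 2.2, the dependence of $\mathcal N(t)-\mathcal N(t')$ on $\omega$ is that of the spectral shift of the pair $S_t\tilde\Omega$, $S_{t'}\tilde\Omega$. Write $S_t^{-1}S_{t'}$ as a product of rank-one factors. A factor of angle $\alpha$ changes the shift by one, on a set of $\omega$ of measure $|\alpha|/2\pi$. Hence
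$$\operatorname{ex}(\mathcal N(t)-\mathcal N(t'))\le\sum_{p\ge2}\sigma_p(S_t-S_{t'}).$$

After multiplying by constant unitaries, we may assume that the value of $S_t$ at $t=i$ is $\operatorname{diag}\big((1-\tau_p^2)^{1/2}\big)$, with $\tau_1\ge\tau_2\ge\cdots$. The Cayley transform of $S_t$ is then $\mathsf t\mathcal D_t\mathsf t$. Here $\mathsf t$ is diagonal with $\mathsf t_p\le\tau_p$, and $\mathcal D_t$ is Herglotz with $\mathcal D_i=i$.

The Schur complement of the $(1,1)$ entry of $\mathcal D_t-\mathcal D_{t'}$ is Herglotz in $t$ and in $-t'$, with value $2i$ at $(t,t')=(i,-i)$. For $s<1$, its entries therefore have $s$th moments at most $C/(1-s)$. Subtracting a rank-one matrix, and using the subadditivity of $\sum\sigma_p^s$, we obtain
$$\mathbb E_{t,t'}\operatorname{ex}(\mathcal N(t)-\mathcal N(t'))\le\frac C{1-s}\Big(\sum_{p\ge2}\tau_p^s\Big)^2.\tag{4.4}$$

*Step 4: the second channel is weak.* Center $B$ at $0$, put $\delta=2^{-m}$, and let $A$ be the support of the flux. Work with the contraction that defines $S_t$ at $t=i$. Since $\Sigma$ is unitary, the $\tau_p$ are the singular values of $Z=\Sigma_{A,3B}$. Let $\mathsf Y=DY^i$. By Lemma 2.1(i),
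$$Z=Z_0+X_A^{-1}ZX_{3B},\qquad Z_0=X_A^{-1}\mathsf Y_AJ\mathsf Y_{3B}^T.$$
Hence $\tau_2\le\sigma_2(Z_0)+C\delta$, and $\tau_{2p+1}\le(C\delta)^p$. By (2.5),
$$\sigma_1\sigma_2(\mathsf Y_{3B})=\|[X,\Sigma_{3B,3B}]\|\le C\delta,\qquad\sigma_1\sigma_2(X_A^{-1}\mathsf Y_A)=\|[X^{-1},\Sigma_{AA}]\|\le C.$$
So $\tau_2\le C\sqrt\delta$ always.

With $z=z_m(x)$, we also have $\mathsf Y_{3B}=(DY^z)_{3B}\,\mathcal T(z,i)$. Therefore
$$\sigma_2(Z_0)\le C\delta\,\|DR\Phi_z\|\,\|DR\Phi_i\|\,/\,\|\mathcal T(z,i)\|.$$
For a unit vector $u$, the number $\|DRu\|^2$ is the width of the Cauchy law of $u^*\mathcal Cu$ after undamping. By (W), it is at most $e^{\sqrt m}$, except with probability $Ce^{-\sqrt m}+o(1)$.

It remains to compare this $\mathcal T(z,i)$ with that of the original system. Undamp first on $3B$ and then on $A$, and apply (2.4) each time. Lemma 2.1(i) gives
$$\|1_{3B}DR\Phi_i\|\le C\delta\|DR\Phi_z\|\,\|\mathcal T(z,i)\|,\qquad\|1_ADR\Phi_z\|\le C\|DR\Phi_i\|\,\|\mathcal T(z,i)\|.$$
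So each undamping multiplies $\|\mathcal T(z,i)\|$ by at most $e^{C\sqrt m}$, except with probability $Ce^{-\sqrt m}+o(1)$.

It follows that $\tau_2\le\sqrt\delta\,e^{-\sqrt m}$, except with probability $\epsilon_B+Ce^{-\sqrt m}+o(1)$. Take $s=1-1/m$ in (4.4), and combine with (4.3) and Step 2. □

### 4.3. Hybrids

Suppose that two systems are joined by *hybrids*, one for each finite union of arcs. A hybrid has the sites and phases of the second system on that union, and those of the first elsewhere.

**Proposition 4.3.** *Suppose that all hybrids are systems satisfying* (L), *with constants that are uniform for large $n$. Suppose that* (M) *holds whenever two hybrids agree off an arc. Suppose also that the sites of each system are asymptotically equidistributed, and that in each hybrid all but $o(n)$ sites are regular. Give the two systems constant flux of total one. Then the difference of the two values of $\mathbb E[\mathcal F\mid E]$ tends to zero in probability.*

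*Proof.* Divide the circle into arcs of length $2^{-q}$, and each of these into four quarters. By Lemma 4.1, move the flux of the first system to the first quarters, with error $\epsilon(q)$.

Next exchange the region at distance at least $2^{-q-3}$ from the flux. Do this one arc of length $2^{-m}$ at a time, in uniformly random order. For every hybrid, Lemma 3.2 bounds the average over all such arcs of its own contribution to $\epsilon_B$ by $C_pm^{-p}+o(1)$. At each step, the exchanged arc is uniform among the arcs still to be exchanged, and also among those exchanged so far. Summing Lemma 4.2 over the steps therefore costs a harmonic sum of order $m$. The total error is at most $C_qm^2(C_pm^{-p}+e^{-c\sqrt m})+o(1)$, which vanishes as $m\to\infty$. Counts at almost all times determine the law of a point process of bounded intensity, so the two root processes have the same subsequential limits.

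Now move the flux to the third quarters, which lie well inside the exchanged region. Exchange the rest of the circle in the same way, and spread the flux out again. The total error is $3\epsilon(q)$. Let $q\to\infty$. □

## 5. The limiting process and the proof of Theorem 1.3

Given two admissible arrays with the same $\kappa$, we form a hybrid by taking $\chi$ and $\beta$ from one array or the other on each arc. A point $y_l$ created at an endpoint receives $\beta_l=1$.

**Lemma 5.1.** *Hybrid arrays are admissible. If two of them agree off an arc $B$, then on the sites at a fixed positive distance from $B$ we have $\sum_p\sigma_p(S'-S)^{1/3}=O(n^{-c})$.*

*Proof.* The bound on $\chi$ is clear. Consequently the measure $|\tau|$, which represents $-1/f$, gives mass at most $C\ell$ to arcs of length $\ell\ge n^{-c/3}$. At distance at least $n^{-c/3}$ from the endpoints, gluing multiplies each $c_l^2$ by $1+O(n^{-c/3})$. This gives the bound on $\tau$, with a smaller exponent.

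If the arrays agree off $B$, then $q=f'/f$ is holomorphic off $B$. There we have $a_j'^2=a_j^2q(x_j)$ and $c_l'^2=c_l^2/q(y_l)$. Hence $r=h'-h/q$ is also holomorphic off $B$. On compact sets off $B$ we have $q=1+O(n^{-c})$. Since $|r|\le Cn^{-c}|\operatorname{Im}z|^{-2}$, subharmonicity of $|r|^{1/3}$ gives $r=O(n^{-c})$ there as well. Writing $q_j=q(x_j)$ and $r_j=r(x_j)$, we get from (2.2)
$$S'_{jk}-S_{jk}=\frac{b_ja_k(\sqrt{q_k/q_j}-1)-a_jb_k(\sqrt{q_j/q_k}-1)+a_ja_k\sqrt{q_jq_k}\,(r_j-r_k)}{x_j-x_k}.$$
Rotate so that $\infty\in B$. The restrictions of $a$ and $b$ then have bounded norm, and the three kernels are holomorphic and $O(n^{-c})$. So the singular values are $O(n^{-c})$ and decay geometrically. □

The next lemma is a rank-two version of the duality used in [6].

**Lemma 5.2.** *Let $(x,y)$ be uniformly distributed over the interlacing configurations of $N$ pairs with $\int\chi=\kappa$. Let all $\beta_l$ and $\omega_j$ be independent and uniform. Then the spectrum of $S\Omega$ has the same law as $\{x_j\}$.*

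*Proof.* Consider quadruples $(A,B,u,v)\in U(N)^2\times(\mathbb{CP}^{N-1})^2$ satisfying $V_uAB=V_vBA$. Give this set the measure
$$\delta\big(V_uAB(V_vBA)^{-1}\big)\,dA\,dB\,du\,dv,$$
where $\delta$ is the Dirac mass on $SU(N)$, interpreted by the coarea formula at regular points. This measure is invariant under $(A,B,u,v)\mapsto(B,A,v,u)$.

Restrict it to the set where $u$ is cyclic for $A$, and put $u'=B^{-1}v$. The equation then says that $B$ conjugates $V_{u'}A$ to $V_uA$. The eigenvalues $x$ of $A$ have density proportional to $|\Delta(x)|^2$, where $\Delta$ is the Vandermonde determinant. Given $A$, the eigenvalues $y$ of $V_uA$ have density proportional to $|\Delta(y)/\Delta(x)|$ on the interlacing set with $\int\chi=\kappa$ [11]. The same holds for the eigenvalues $y'$ of $V_{u'}A$. By Weyl's formula, integration over $B$ contributes $\delta(y-y')/|\Delta(y)|^2$, with $B$ uniform on the torus of intertwiners.

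The Vandermonde factors cancel, so $(x,y)$ is uniform. The phases of $u$ and $u'$ are uniform as well. Hence $B$ is conjugate to $S\Omega$, with the law described in the lemma.

Almost surely all entries of $S$ are nonzero. The multi-affine polynomial $\det(1-S\Omega)$ is then irreducible, so every fixed nonzero vector is almost surely cyclic for $S\Omega$. Thus $v$ is almost surely cyclic for $B$, and the restricted measure is still invariant under the involution. So $A$ and $B$ have the same spectral law. □

*Proof of Theorem 1.3.* The gaps of the array in Lemma 5.2 form two independent uniform partitions, of lengths $\kappa$ and $1-\kappa$. So the rescaled points $x_j$, and hence the rescaled eigenphases of $S\Omega$, converge to $\Xi_\kappa$.

With probability tending to one this array is admissible. For $\chi$ and for the number of sites, use concentration for sums of exponentials. For $\tau$, use Hoeffding's inequality and the fact that its atoms are $O(n^{-c})$.

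Also, all but $o(N)$ sites are regular. Indeed, let $x_j$ and $y_l$ be adjacent, and let $\tilde f(z)=f(z)(z-x_j)/(z-y_l)$. Then $O_{jl}^2=|\tilde f(x_j)/\tilde f(y_l)|$. By the integral formula for $\log f$, this is bounded below in terms of the ratios of the three adjacent gaps. So $S_{jj}=\sum_lO_{jl}^2\beta_l$ contains two terms with independent phases and tight inverse weights.

By Lemma 5.1, the hybrids of this array and the array of Section 2.3 satisfy (M) and have mostly regular sites. With uniform phases they satisfy (W) and (L). Proposition 4.3 gives the theorem. The argument applies to any sequence of values of $\kappa$ in a compact subset of $(0,1)$, so the convergence is uniform there. □

## 6. The local law and the proof of Theorem 1.1

Let $E$ be uniform on a compact set on which $\rho\ge c$ and $c\le\kappa\le1-c$, and on which $F$ is uniformly differentiable. By Egorov's theorem, such sets exhaust $\gamma_T$. We shall discard further sets of energies, depending on $n$, of arbitrarily small measure.

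We use the array of Section 2.3, with $\zeta=\zeta_n(E)$ in a compact subset of the upper half-plane. Some sites are Gaussian and the others are uniform. The center is
$$w_j=\xi_j-E+i\eta\ \text{ on Gaussian sites},\qquad w_j=\zeta\ \text{ on uniform sites},\qquad\eta=n^{-0.55}.$$
Undamping on an arc adds to the $\xi_j$ a common Cauchy variable of scale $\eta$. Since $\eta\sqrt n\to0$, the first part of (L) holds. The difficulty is the second part.

We shall use one symmetry. Replacing $Z_k$ by $e^{ik\alpha/n}Z_k$ for $|k|<2n$ preserves the law. At levels up to $0.9\log_2n$, it asymptotically conjugates $\mathcal T$ by $\operatorname{diag}(e^{i\alpha/2},e^{-i\alpha/2})$. We call this a *gauge rotation*.

**Lemma 6.1.** *For any choice of the set of uniform sites,* (W) *holds, both for $\Omega$ and for contractions in which some sites are at their centers. At the center, $\mathbb E\|DR\phi\|^2\le C\|\phi\|^2$. For $\zeta=i$ and $\|\phi\|=1$, we also have $\mathbb P(|\phi^*\mathcal C\phi|<\epsilon)\le C\epsilon$. The tuned values $\xi_j^*$ are tight.*

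*Proof.* Compute $\Psi=\phi^*\mathcal C\phi$ with $\zeta=i$ in the definition of $\mathcal C$. It is Herglotz in each $w_j$. The functions $\operatorname{Im}\Psi$, $\operatorname{Re}[\Psi/(\Psi+it)]$ and $\operatorname{Re}[i\epsilon/(\Psi+i\epsilon)]$ are positive and pluriharmonic.

Averaging over a uniform site replaces $w_j$ by $\zeta$. By Harnack's inequality in this common value, we may replace it by $i$. The law of $E$ is dominated by a Cauchy law, so averaging over $E$ replaces $-E$ by $i$, up to a constant. At the resulting point $D_j^{-2}\le C(1+\xi_j^2)$. Since $\operatorname{Im}\Psi=\|DR\phi\|^2$, the Cauchy–Schwarz inequality gives
$$|\Psi|+1/\operatorname{Im}\Psi\le C(\|D^{-1}\phi\|^2+\|D^{-1}S^*\phi\|^2),$$
which has bounded expectation.

This proves the bounds for $\zeta=i$. The upper bounds follow for general $\zeta$ by polarization and the affine relation between the blocks of $\mathcal C$. They extend to vectors that depend on $E$ within a fixed space of bounded dimension, which covers all vectors used above. Finally, $\xi_j^*=\xi_j-1/\mathsf G_{jj}$. □

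### 6.1. Growth without a local law

In this subsection all sites are Gaussian and $\zeta=i$. Let $v$ be a null solution, with $s$ chosen uniformly among the null directions. Let $x$ be uniform on the circle, and let $k$ be a uniform integer in $[0.3\log_2n,\,0.4\log_2n]$. Put
$$\Delta_k=\log|v(z_{k+1}(x))|-\log|v(z_k(x))|.$$
By subharmonicity, $\mathbb E[\Delta_k\mid E,k]\ge0$.

**Lemma 6.2.** *For every $\epsilon>0$ there is $c>0$ such that $\mathbb P(\mathbb E[\Delta_k\mid E,k]<c)\le\epsilon$ for large $n$.*

*Proof.* Otherwise, along a subsequence, the conditional mean tends to zero on a set of pairs $(E,k)$ of measure bounded below. Condition on this set. Lemma 6.1 remains valid, with larger constants.

Rescale so that $x$ becomes $0$ and $z_k(x)$ becomes $i$. For $1\le a,b\le M$, let system $ab$ use the $a$th of $M$ independent copies of $\xi$ on the negative half-line, and the $b$th of $M$ further copies on the positive half-line. By (3.1), we can pass to a joint limit in law of all the functions $\mathcal T$ and $Q$. The Laplacian of $\log|v|$ is $2|\det(v,v')|^2/|v|^4$, so in the limit each null solution has a constant direction $\mathsf v^{ab}$ on the upper half-plane.

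Call an interval *transparent* if $\mathcal T(\cdot,i)$ continues holomorphically across it from above. We claim that almost surely there is no such interval.

On a transparent interval, Lemma 2.1(ii) shows that $(\bar z-w)\mathcal P(z,w)$ has real-analytic boundary values. By Lemma 2.1(iii), transparency and these boundary values are shared by all systems that agree on the interval. Consider the diagonal entry of $\mathcal P$ corresponding to the column of $\Phi_z$ in the range of $P$. By (2.6), it is the kernel of $-\mathsf G$ on geometric sequences. By Lemma 6.1, its boundary value does not vanish identically.

If the claim failed, then with some probability $p_0>0$ a fixed interval would be transparent, with this boundary value of a fixed sign and bounded away from zero. Split the interval into $L'$ pieces. For each piece, form a system that keeps $\xi$ on that piece and is resampled elsewhere. Given $(E,k)$, these $L'$ systems are independent and have the same law up to translation.

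Take $L\times L$ blocks as in Lemma A.2, one over each piece, at a sufficiently small scale. Their basis vectors are approximated by combinations of geometric sequences, and (W) controls the error. So with probability at least $p_0/2$, all $L'$ blocks are definite, with the same sign and a margin independent of $L$. On a set of $(E,k)$ of measure at least $p_0/4$, a single block is then definite with conditional probability at least $(p_0/4)^{1/L'}$. For large $L'$ and $L$, this contradicts Lemma A.2, since $c\le\kappa\le1-c$. The claim follows.

Suppose that $\mathsf v^{ab},\mathsf v^{ab'},\mathsf v^{ab''}$ are distinct. By Lemma 2.1(iii), $\mathcal T^{ab}(z,i)^{-1}$ sends these three fixed points of $\mathbb{CP}^1$ to functions that are meromorphic across the negative half-line. This produces a transparent interval. So each row of the table $(\mathsf v^{ab})$ contains at most two values, and likewise each column.

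Each row has a value occurring in at least $M/2$ columns, and there can be at most four such values. So one value fills at least $M^2/8$ entries. Taking $M$ large, we get $\mathbb P(\mathsf v^{11}=\mathsf v^{22})\ge1/100$.

Systems $11$ and $22$ are conditionally independent. So this bound persists when any gauge rotation is applied to $\mathsf v^{22}$ alone. This is possible only if, with positive probability, $\mathsf v^{11}$ is a coordinate direction. By (3.3), a diagonal entry of $\mathcal P(i,i)$ then vanishes with positive probability, contrary to Lemma 6.1. □

### 6.2. Absorption

For a contraction $\Omega$, put
$$\mathcal A(z)=|\operatorname{Im}z|\,(DR\Phi_z)^*DR\Phi_z,\qquad\mathcal G(z)=\mathcal T(z,i)^*\mathcal A(z)\mathcal T(z,i)=\sum_j\frac{|\operatorname{Im}z|\,D_j^2\,(Y_j^i)^*Y_j^i}{|x_j-z|^2}.$$
By (2.5),
$$\det\mathcal A(z)=\det\mathcal G(z)=\tfrac12(\operatorname{Im}z)^2\,\|[(X-z)^{-1},\Sigma]\|_{HS}^2\le4.\tag{6.1}$$
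The matrix $\mathcal G$ is harmonic in $z$, and $\mathcal A$ is pluriharmonic in the $w_j$. Since $\sqrt{\det}$ is concave, $\sqrt{\det\mathcal G}$ is superharmonic in each of these variables. By (2.6), it does not depend on the $\zeta$ used to define $S$ and $\Omega$.

**Lemma 6.3.** *After discarding a small set of energies, the center of every hybrid satisfies $\det\mathcal G(z)\ge c$ at all levels up to $0.1\log_2n$, with probability tending to one.*

*Proof.* First let all sites be Gaussian, with $\zeta=i$.

*A good level.* Call $k$ a *record* if $\Delta_k+\dots+\Delta_{l-1}\ge c(l-k)/4$ for all later $l$ in the range of Lemma 6.2. By the rising sun lemma, the sum of $\Delta_k-c/4$ over the levels that are not records is nonpositive. The second moments of $\Delta_k$ are bounded. So Lemma 6.2 and the Cauchy–Schwarz inequality show that, for most $E$, the expected density of records is bounded below. A record $k_0$ that is not close to the end of the range implies $\mathcal E_q$, for large $q$.

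Let $B$ be an arc of length $2^{-k_0}$, containing $\ell\asymp n2^{-k_0}$ sites. For $j\in B$, let $\varphi=\mathsf Ge_j/\mathsf G_{jj}$; this vector does not depend on $\xi_j$. Apply Lemma 3.4 with $\mu_l=1_B(l)/(1+w_l^2)$, and with $\phi$ a normalized column of $S^{-1}\Phi_z$ for $z$ at level $k_0$ over $B$. As $\xi_j^*$ is tight, this shows that $n|Y_j|^2/\|We_j\|_\mu^2$ is tight.

Combine this with Lemma 3.3, (2.6) and (3.2). For most $E$ there is a level $k_0$ such that, with probability at least $c$ for a uniform $j\in B$:

- $|\xi_j^*|\le C$ and $\|1_B\varphi\|^2\le C\ell$;
- at least half of $\|1_B\varphi\|^2$ comes from sites at distance at least $c|B|$ from $x_j$.

*Absorption in the mean.* Add $i\eta'$ to $w_l$ on $B$, where $\eta'=\epsilon/\ell$ with $\epsilon$ small. Let $\mathsf G^{(j)}$ be the resolvent with $w_j=\infty$. The new vector $1_B\varphi$ is $(1+i\eta'\mathsf G^{(j)}_{BB})^{-1}$ times the old one. By Wegner's estimate, $\eta'\|\mathsf G^{(j)}_{BB}\|\le\sqrt\epsilon$ except with probability $C\sqrt\epsilon$. So $1_B\varphi$ hardly changes.

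The new $\xi_j^*$ is bounded and has imaginary part of order $\eta'\|1_B\varphi\|^2$. Integrating over $\xi_j$ gives $\mathbb E_{\xi_j}|\mathsf G_{jj}|^2\ge c/(\eta'\|1_B\varphi\|^2)$. By (2.6),
$$\mathbb E\Big[\sum_{j,l\in B}|\Sigma_{jl}|^2\,\frac{|x_j-x_l|^2}{|B|^2}\ \Big|\ E\Big]\ge c\,\ell\eta'=c\epsilon.$$
Thus (6.1) has conditional mean at least $c$, at level $k_0$ over $B$.

The center is a harmonic average of this contraction, over real shifts of scale at most $\eta$ inside and outside $B$. Such shifts change the law by $o(1)$. By superharmonicity and rotation invariance, the center satisfies $\mathbb E[\det\mathcal G(z)\mid E]\ge c$ at all points of level $0.3\log_2n$.

*Concentration.* Let $I$ be an arc of length $n^{-0.1}$, and take $n^{0.2}$ equally spaced points $z_a$ of that level over $I$. Put $f_a=\operatorname{Im}z_a\,(X-z_a)^{-1}$ and
$$\mathcal D=\sum_a\|[f_a,\Sigma]\|_{HS}^2=2\sum_a\det\mathcal G(z_a).$$
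Since $\sum_a|f_a|^2\le C$, the function $\mathcal D$ is Lipschitz for the trace norm.

Change the center on an arc $B$. By (2.1) and a dyadic decomposition, $\Sigma_{BB^c}$ is within $n^{-10}$ of a matrix of rank $C\log^2n$. By Lemma 2.2, on the event $\max|\xi_j|\le n$, the change of $\Sigma_{B^cB^c}$ has trace norm at most $C\log^2n$. The commutator $[f_a,\Sigma_{BB}]$ has rank at most two, and its norm is at most twice the oscillation of $f_a$ on $B$. So $\mathcal D$ changes by at most $C\log^2n$ if $|B|\le n^{-0.3}$, and also if $B$ is at distance at least $|I|/10$ from $I$.

McDiarmid's inequality over $n^{0.3}$ arcs now gives $\mathcal D\ge cn^{0.2}$ for all $I$ in a grid, with probability tending to one. For the center that is identically zero, the same bound holds because $\mathcal A=\operatorname{Im}\mathcal M$. In a hybrid, each $I$ contains a comparable subarc lying well inside one region. The estimate for distant $B$ transfers the bound to that subarc. Superharmonicity in $z$ completes the proof. □

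### 6.3. The local law

**Proposition 6.4.** *After discarding a small set of energies, there is a choice of $\zeta=\zeta_n(E)$ in a compact set, with $\arg\zeta-\pi\kappa(E)\to0$ in probability, for which every hybrid satisfies* (L).

*Proof.* All quantities refer to centers, and $\zeta$ is arbitrary for now. Put $M(z)=\mathcal T(z,i)$.

*A Hardy space bound.* Let $\mathsf w$ be the restriction of $\mathcal G$ to the circle of level $0.1\log_2n$. By Lemma 6.3, $\det\mathsf w\ge c$. By (6.1) and Harnack's inequality, the mean of $\mathsf w$ over any arc has determinant at most $C$. Since $\mathsf w^{-1}\le C\operatorname{adj}\mathsf w$, this is the matrix $A_2$ condition. Hence each $e^*\mathsf we$ is a scalar $A_2$ weight, and the reverse Hölder inequality gives
$$\int\|\mathsf w\|^{1+\epsilon}\le C\|\mathcal A(i)\|^{1+\epsilon}.$$
At that level and at its mirror image,
$$\|M\|^2\le\|\mathcal G\|\,\|\mathcal A^{-1}\|\le C\|\mathcal G\|\,\|\mathcal A\|,$$
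and $\mathbb E\|\mathcal A\|\le C$ by Lemma 6.1. So for some $p>1$, the $H^p$ norms of $M$ on the two discs bounded by these circles are tight.

*The jump is deterministic.* Choose $x$ uniformly, and choose a level $k$ uniformly in $[\frac1{20}\log_2n,\frac1{11}\log_2n]$. Let $z=z_k(x)$. By the Littlewood–Paley inequality, $M$ is asymptotically constant on bounded hyperbolic neighborhoods of $z$ and of $\bar z$. Put $\mathcal J=\mathcal T(\bar z,z)=M(\bar z)M(z)^{-1}$.

Suppose that two centers agree on an arc of length $2^{-k}$ adjacent to $x$. Then $Q=M^{-1}M'$ is holomorphic across the arc and tight, by (3.1). It is asymptotically constant on each side, so the two constants coincide. Thus $\mathcal J-\mathcal J'\to0$ in probability.

Take two independent all-Gaussian centers, and a third that agrees with the first to the left of $x$ and with the second to the right. The three values of $\mathcal J$ asymptotically coincide. So $\mathcal J$ is asymptotically a function of $(E,k)$ alone. By gauge invariance it is diagonal.

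On the circle of level $k$ we now have $M(\bar z)-\mathcal JM(z)\to0$ in measure, and hence in $L^{p'}$ for $1<p'<p$. The functions $M(z)$ and $M(\bar z)$ have nonnegative and nonpositive frequencies, respectively. By M. Riesz's theorem,
$$M(z)\to I,\qquad M(\bar z)-\mathcal J\to0\qquad\text{in }L^{p'}.\tag{6.2}$$

*The choice of $\zeta$.* Apply this first with $\zeta=i$. By Lemma 2.1(ii) and (2.6), there is a nonrandom number $\zeta_n(E)$ such that $\mathsf G$ acts asymptotically as $1/\zeta_n(E)$ on the geometric sequences in the range of $P$. It lies in a compact set, by Lemmas 6.1 and 6.3.

The blocks of Lemma A.2, with $k=\lfloor n^{1/30}\rfloor$, then tend at the center to $\zeta_n^{-1}I$. After undamping, their mean spectral measure tends to the law of the reciprocal of a Cauchy variable with parameter $\zeta_n$. This law gives mass $\arg\zeta_n/\pi$ to the negative axis. So Lemma A.2 gives $\arg\zeta_n-\pi\kappa(E)\to0$.

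Now take $\zeta=\zeta_n(E)$. By (2.6), $\mathcal C$ acts asymptotically as $i$ on the same vectors. Hence one diagonal entry of $\mathcal J$ tends to $1$, and $\mathcal J\to I$ because $\det\mathcal J=1$.

In a hybrid, compare with the all-Gaussian center at points $x$ of the Gaussian region, and with the zero center at the other points. In both cases $\mathcal J\to I$. So (6.2) holds for the hybrid, with $\mathcal J=I$. This is (L). □

*Proof of Theorem 1.1.* Choose $\zeta$ as in Proposition 6.4. Let two hybrids agree off $B$. By (L), $Q\to I$ off the real axis. By the tightness of $Q$, this convergence holds on all compact sets off $B$. Lemma 2.1(iii) writes the difference of the matrices $\Sigma^0_{oo}$ as a small holomorphic kernel, multiplied on the two sides by $DY^i$ and $DY'^{\,i}$. In a chart with $\infty\in B$, these factors have tight norms, by Lemma 6.1. So (M) holds.

By Proposition 4.3, the all-Gaussian and the all-uniform systems have asymptotically the same root process, in probability with respect to $E$. The roots of the first are the numbers $n\rho(E)(E-\lambda_i)$. The roots of the second approach $\Xi_{\kappa(E)}$ in law, by Theorem 1.3 and the identity $\Xi_\kappa=\Xi_{1-\kappa}$. This process is invariant under reflection. The discarded energies have arbitrarily small $\gamma_T$-measure, so the theorem follows. □

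*Proof of Corollary 1.2.* Let $\varphi\ge0$ be continuous with compact support in $(0,\infty)$. Up to $o(1)$, the sum $\frac1n\sum_{\lambda_i\in I}\varphi(n(\lambda_{i+1}-\lambda_i))$ is the integral over $E\in I$ of
$$\sum_{\lambda_i\in[E,E+1/n]}\varphi(n(\lambda_{i+1}-\lambda_i)).$$
This is a bounded local functional, almost surely continuous for the limiting process. Theorem 1.1 and Fatou's lemma show that every vague limit dominates the stated measure. That measure has mass $\gamma_T(I)$, which is the limit of the total masses. Hence the convergence is weak, with the stated limit. □

## Appendix

### A.1. Counting eigenvalues

Let $N_n(E)$ be the number of eigenvalues of $\mathbf T_n$ below $E$.

**Lemma A.1.** (i) *Uniformly on compact sets, $\mathbb EN_n(E)=nF(E)+O(\log^2n)$.*

(ii) *For almost every $E$, we have $0<\kappa(E)<1$.*

(iii) *In the setting of Section 6, let $B$ consist of $b=4m$ consecutive Gaussian sites. As $n\to\infty$ and then $b\to\infty$, the conditional mean of $b^{-1}\sum_{j\in B}p(\xi_j^*)$, given $E$ and the phases outside $B$, tends to $\rho(E)/4$ in probability.*

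*Proof.* Up to diagonal phases, the entries of $P=P^{(n)}$ in the Fourier basis are
$$\frac{\sin(\pi(j-k)/4)}{4n\sin(\pi(j-k)/4n)}.$$
Use Taylor expansions on dyadic boxes. For a block $B$ of $b=4m$ sites, they show that $P_{BB^c}$ and $P_{BB}-P^{(m)}$ are within $b^{-10}$ of matrices of rank $C\log^2b$.

By interlacing, a perturbation of a $b\times b$ unitary matrix by rank $r$ and norm $b^{-2}$ changes the second term of (4.1) by $O(r+1)$, plus the number of eigenphases within $Cb^{-2}$ of zero. That number has bounded mean, because the phases have bounded densities.

(i) Compare $S^{(m+m')}$ with $S^{(m)}\oplus S^{(m')}$, and note that $\mathbb EN_n(0)=n/2$. This gives
$$\mathbb EN_{m+m'}=\mathbb EN_m+\mathbb EN_{m'}+O(\log^2(m+m')).$$
Such an almost additive sequence is within $C\log^2n$ of $n$ times its limiting slope, which is $F(E)$.

(ii) An eigenvalue with unit eigenvector $\psi$ equals $\sum_j\xi_j|\psi_j|^2$. Averaging over one $\xi_j$ at a time, the mean density $\rho_n$ satisfies
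$$E\rho_n(E)=\frac1n\sum_{j=1}^{4n}\mathbb E[\xi_j^*p(\xi_j^*)]\le\frac4{\sqrt{2\pi e}}<1.$$
This bound passes to $\rho$. So $0<\kappa(E)\le F(E)<1$ for almost every $E\ge0$, and symmetry handles $E<0$.

(iii) Given the outer phases, the system reduces to the unitary matrix $S_{BB}+S_{BB^c}G^\circ S_{B^cB}$, where $G^\circ$ is computed with $\Omega=0$ on $B$. By the rank estimate and Lemma 6.1, with probability $1-C/b$ this is within $b^{-2}$ of a perturbation of $S^{(m)}$ of rank $C\log^2b$.

Shift the $\xi_j$ on $B$ by $\epsilon=b^{-3/4}$. By (i), the conditional mean number of crossings is $m(F(E)-F(E-\epsilon))+O(\log^2b)$. The rate of crossings is the conditional mean of $\sum_{j\in B}p(\xi_j^*)$. During the shift, this rate changes by $O(b\cdot\epsilon\sqrt b)$, by the total variation bound for a Gaussian shift. Divide by $b\epsilon$. □

### A.2. The corner of the resolvent

Let $\mathsf G_{[k]}$ be the upper left $k\times k$ corner of $(\mathbf T_n-E)^{-1}$, written in the Fourier basis of $\mathbb C^k$. All its $L\times L$ diagonal blocks have the same spectral law. The opposite corner is its mirror image.

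**Lemma A.2.** *Let $E$ be as in Section 6, and let $n^c\le k\le n^{0.9}$. Given $E$, the expected fraction of the eigenvalues of an $L\times L$ diagonal block that lie below $-C/\sqrt L$ is at most $\kappa(E)+\epsilon_L+o(1)$. The expected fraction above $C/\sqrt L$ is at most $1-\kappa(E)+\epsilon_L+o(1)$. Here $\mathbb E\epsilon_L\le C\log^2L/L$.*

*Proof.* By the Schur complement formula, the number of negative eigenvalues of $\mathsf G_{[k]}$ is the difference between those of $\mathbf T_n-E$ and of its principal submatrix of size $n-k$. By Lemma A.1(i), its conditional mean is
$$nF(E)-(n-k)F\big(E/\sqrt{1-k/n}\big)+O(\log^2n)=k(\kappa(E)+o(1)).$$

The commutator of $\mathsf G_{[k]}$ with the cyclic shift has rank at most four. Cover the entries outside the diagonal blocks by dyadic boxes whose distance from the diagonal is comparable to their size. By (W) and (2.1), a box of size $\ell$ is within $(\ell+L)^{-2}$ of a matrix of expected rank $C\log(\ell+L)$.

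Summing over the boxes, $\mathsf G_{[k]}$ is within $C/\sqrt L$ of its block diagonal part plus a matrix of expected rank $Ck\log^2L/L$. Interlacing gives the lemma. □

## References

[1] Aizenman, M. and Warzel, S. (2015). On the ubiquity of the Cauchy distribution in spectral problems. *Probab. Theory Related Fields* **163** 61–87.

[2] Beckermann, B. and Townsend, A. (2017). On the singular values of matrices with displacement structure. *SIAM J. Matrix Anal. Appl.* **38** 1227–1248.

[3] Bogomolny, E. (2020). Spectral statistics of random Toeplitz matrices. *Phys. Rev. E* **102** 040101.

[4] Bogomolny, E., Gerland, U. and Schmit, C. (1999). Models of intermediate spectral statistics. *Phys. Rev. E* **59** R1315–R1318.

[5] Bogomolny, E. and Giraud, O. (2021). Statistical properties of structured random matrices. *Phys. Rev. E* **103** 042213.

[6] Bogomolny, E., Giraud, O. and Schmit, C. (2011). Integrable random matrix ensembles. *Nonlinearity* **24** 3179–3213.

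[7] Bogomolny, E. and Schmit, C. (2004). Spectral statistics of a quantum interval-exchange map. *Phys. Rev. Lett.* **93** 254102.

[8] Bryc, W., Dembo, A. and Jiang, T. (2006). Spectral measure of large random Hankel, Markov and Toeplitz matrices. *Ann. Probab.* **34** 1–38.

[9] Dauvergne, D. and Zhang, L. (2024). Characterization of the directed landscape from the KPZ fixed point. Preprint.

[10] Fan, J., Yang, F. and Yin, J. (2026). Localization lengths of power-law random band matrices. arXiv:2604.12248.

[11] Forrester, P. J. and Rains, E. M. (2006). Jacobians and rank 1 perturbations relating to unitary Hessenberg matrices. *Int. Math. Res. Not.* Art. ID 48306.

[12] Garnett, J. B. (2007). *Bounded Analytic Functions*, revised ed. Springer, New York.

[13] Hammond, C. and Miller, S. J. (2005). Distribution of eigenvalues for the ensemble of real symmetric Toeplitz matrices. *J. Theoret. Probab.* **18** 537–566.

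[14] Levitov, L. S. (1990). Delocalization of vibrational modes caused by electric dipole interaction. *Phys. Rev. Lett.* **64** 547–550.

[15] Mirlin, A. D., Fyodorov, Y. V., Dittes, F.-M., Quezada, J. and Seligman, T. H. (1996). Transition from localized to extended eigenstates in the ensemble of power-law random banded matrices. *Phys. Rev. E* **54** 3221–3230.

[16] Ruijsenaars, S. N. M. (1995). Action-angle maps and scattering theory for some finite-dimensional integrable systems III. *Publ. Res. Inst. Math. Sci.* **31** 247–353.

[17] Sen, A. and Virág, B. (2011). Absolute continuity of the limiting eigenvalue distribution of the random Toeplitz matrix. *Electron. Commun. Probab.* **16** 706–711.

[18] Sen, A. and Virág, B. (2013). The top eigenvalue of the random Toeplitz matrix and the sine kernel. *Ann. Probab.* **41** 4050–4079.
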